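\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\veps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\ind}{\mathbf 1}
\newcommand{\La}{\mathcal L}
\newcommand{\Wp}{\mathcal W_p}
\newcommand{\Sp}{\mathcal S_p}
\newcommand{\Mp}{\mathcal M_p}
\newcommand{\Er}{\mathcal E}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
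\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The least possible $L^p$ loss for rough wave equations]{The least possible $L^p$ loss for wave equations with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq2$ we construct a uniformly elliptic operator on the torus, with continuous coefficients, whose wave propagators lose only a power of $\log\la$ in $L^p$ at frequency $\la$, for all $1\leq p\leq\infty$ and uniformly in time. For this operator the exponent $(n-1)|\frac1p-\frac12|$ of Peral, Miyachi and Seeger--Sogge--Stein can thus be replaced by any positive number. The same bound holds for every bounded function of the operator. Conversely, we prove that every divergence-form wave equation with bounded measurable, uniformly elliptic coefficients loses at least a power of $\log\la$ if $p\neq2$. For $C^r$ coefficients, $0<r\leq\frac12$, the least possible loss of derivatives is comparable to $nr|\frac1p-\frac12|$. For the Schr\"odinger group of a separated operator we find it exactly.
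\end{abstract}

\maketitle

\section{Introduction}

In this article we show that roughness of the coefficients can remove the loss of derivatives in $L^p$ for the wave equation, up to a logarithm, and that a logarithm always remains.

\subsection{Setting}

Let $n\geq2$, and write
\[
\alpha(p):=\Big|\frac1p-\frac12\Big|
\]
for $1\leq p\leq\infty$. Littman \cite{Littman} discovered that the Euclidean wave equation is ill posed in $L^p$ for $p\neq2$. Peral \cite{Peral} and Miyachi \cite{Miyachi} proved that $\cos(t\sqrt{-\Delta})$ loses exactly $(n-1)\alpha(p)$ derivatives, and Seeger, Sogge and Stein \cite{SSS} found the same sharp exponent for all wave equations with smooth coefficients.

The Hardy spaces for Fourier integral operators \cite{Smith,HPR} have made it possible to go beyond smooth coefficients. Hassell and Rozendaal \cite{HR} used them to show that at most $(n-1)\alpha(p)$ derivatives are lost for $C^{1,1}$ coefficients, in a range of $p$ around $2$. Liu, Rozendaal and Song extended these spaces to $p<1$ in \cite{LRS1}, and in this way reached $p=1$ and $p=\infty$ in \cite{LRS2}, for coefficients in $C^{1,1}\cap C^r$ with $r>\frac{n+1}2$.

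Less regularity is needed for \emph{separated} operators
\begin{equation}\label{eq:sep}
L=-\sum_{i=1}^n\partial_{i}\big(a_i(x_i)\partial_{i}\big).
\end{equation}
Frey and Portal \cite{FP} obtained the Peral--Miyachi estimate for Lipschitz $a_i$. For $a_i$ of bounded variation, Lee and Rose \cite{LR} recently proved a transference theorem which compares $L^p$ norms of spectral multipliers with their Euclidean counterparts, both from above and from below.

\subsection{Motivation for the present work}

These results say that a medium which is not too rough behaves like a smooth one. They leave open whether the loss of $(n-1)\alpha(p)$ derivatives is forced by ellipticity and dimension alone. There is reason to think that it is. Every uniformly elliptic operator has Gaussian heat kernel bounds and finite propagation speed, and blowing it up at a typical point produces an operator with constant coefficients. Such a blow-up transplants the Euclidean obstructions for scale-invariant multiplier problems, as in \cite{KST}. We know of no uniformly elliptic operator in the literature whose wave propagators have been shown to lose fewer than $(n-1)\alpha(p)$ derivatives on an interval of times.

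We therefore ask how small the loss can be.

\subsection{Main results and techniques}

Let $L=-\dv(A\nabla)$ be uniformly elliptic on $\T^n=\R^n/\Z^n$. Fix a smooth $\ph:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. We measure the loss at frequency $\la$ by
\begin{align*}
\Wp(\la)&:=\sup_{0\leq t\leq1}\big\|\cos(t\sqrt L)\ph(\sqrt L/\la)\big\|_{\La(L^p)},\\
\Sp(\la)&:=\sup_{0\leq t\leq1}\big\|e^{itL}\ph(\sqrt L/\la)\big\|_{\La(L^p)},\\
\Mp(\la)&:=\sup\big\{\|F(\sqrt L)\|_{\La(L^p)}\ \big|\ |F|\leq\ind_{[0,2\la]}\big\}.
\end{align*}
No smoothness is required of $F$. Hence $\Mp$ dominates $\Wp$ and $\Sp$, and it would still do so if the suprema were taken over all $t\in\R$.

Our main result, Theorem \ref{thm:main}, provides a continuous $A$, uniformly as close to the identity as one likes, such that
\begin{equation}\label{eq:introupper}
\Wp(\la)\leq\Mp(\la)\lesssim(\log\la)^{12n\alpha(p)}
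\end{equation}
for all $1\leq p\leq\infty$. In particular, by Corollary \ref{cor:Sobolev},
\[
\sup_{t\in\R}\|\cos(t\sqrt L)f\|_{C^{s-\veps}(\T^n)}\lesssim\|f\|_{C^s(\T^n)}
\]
whenever $0<\veps<s<1$. For smooth coefficients one would need $\veps\geq\frac{n-1}2$ here. A version on $\R^n$ is given in Remark \ref{rem:Rn}.

Apart from the power of the logarithm, \eqref{eq:introupper} is best possible. By Theorem \ref{thm:lower}, \emph{every} bounded measurable and uniformly elliptic $A$ satisfies
\[
\Wp(\la)\gtrsim(\log\la)^{\frac{n-1}{n+5}\alpha(p)}.
\]

The same two theorems deal with H\"older coefficients. For $0<r<\frac12$ there is an $A\in C^r$ with
\begin{equation}\label{eq:introHolder}
\Mp(\la)\lesssim\big(\la^r(\log\la)^2\big)^{2n\alpha(p)},
\end{equation}
which improves on the smooth exponent as soon as $r<\frac{n-1}{2n}$. On the other hand, every $A\in C^r$ satisfies $\Wp(\la)\gtrsim\la^{\frac r{2+r}(n-1)\alpha(p)}$.

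Our examples are separated, and in that class Theorem \ref{thm:separated} says more. If the coefficients in \eqref{eq:sep} lie in $C^r$ for some $0<r\leq\frac12$, then
\[
\Wp(\la)\gtrsim\la^{2r(n-1)\alpha(p)}\quad\text{and}\quad\Sp(\la)\gtrsim\la^{2rn\alpha(p)}.
\]
Thus the power of $\la$ in \eqref{eq:introHolder} is optimal among separated operators, and no separated operator with $C^{1/2}$ coefficients improves on the Peral--Miyachi exponent. We do not determine the optimal power of the logarithm, nor the exact least exponent for $\Wp$ in the H\"older classes.

To prove \eqref{eq:introupper} we confine every high-frequency eigenfunction of a one-dimensional operator to an interval not much longer than its wavelength. A coefficient which oscillates at frequency $2k$ acts as a mirror for waves of frequency $k$. We superpose such mirrors, for all frequencies and near all points, and show that they do not disturb one another. A very small random perturbation then prevents tunneling between distant cavities.

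Several ingredients come from earlier work. Resonant oscillating coefficients go back at least to Colombini, De Giorgi and Spagnolo \cite{CDS}. Castro and Zuazua \cite{CZ} used them to build H\"older media with a sequence of concentrated eigenfunctions; see also Koch, Smith and Tataru \cite{KoST}. These are the closest precedents known to us. There, one sequence of eigenfunctions serves to disprove an estimate, whereas here all eigenfunctions must be controlled in order to prove one. Mirrors of gradually varying period are standard in optics \cite{SFSK}. The removal of resonances follows the theory of Anderson localization \cite{GMP,Wegner,DK}. That irregular geometry can improve $L^p$ spectral theory was observed for fractals by Strichartz \cite{Strichartz}, through the different mechanism of spectral gaps.

For the logarithmic lower bound we use the subadditive energies of homogenization theory \cite{DM,AKM}. Their monotonicity forces an arbitrary medium to be almost homogeneous at some scale, and at that scale waves disperse as they do in Euclidean space.

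\subsection{Organization of this article}

Section \ref{sec:prelim} contains standard facts about elliptic operators. The examples are constructed in Section \ref{sec:upper}, and the lower bounds are proved in Section \ref{sec:lower}. The homogenization estimate is in Appendix \ref{sec:hom}.

\subsection{Notation and terminology}

We write $\T=\R/\Z$, and $\La(X)$ denotes the bounded operators on a Banach space $X$. The notation $f\lesssim g$ means that $f\leq Cg$ for a constant $C$ which may depend on the dimension and on the operator, but not on frequencies or scales. An average is denoted by $\fint$, and $\sinc x:=x^{-1}\sin x$. For $0<s<1$ we abbreviate the Besov space $B^s_{p,p}$ to $B^s_p$, so that $B^s_\infty=C^s$.

\section{Preliminaries}\label{sec:prelim}

This section fixes the class of operators and records the elementary estimates that we need.

\subsection{Elliptic operators}\label{subsec:elliptic}

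\begin{definition}
An \emph{elliptic operator} is the self-adjoint operator $L=-\dv(A\nabla)$ on $L^2(\T^n)$ with form domain $H^1(\T^n)$, where $A$ is a measurable field of real symmetric matrices and $\Lambda^{-1}\leq A\leq\Lambda$ for some $\Lambda\geq1$.
\end{definition}

Such an operator has discrete spectrum. Its heat kernel is nonnegative, has integral one, and satisfies a Gaussian upper bound \cite{Aronson}. It follows that
\begin{equation}\label{eq:heat}
\|f-e^{-tL}f\|_p\lesssim t^{-n/2}\int_{\R^n}e^{-c|h|^2/t}\|f(\cdot+h)-f\|_p\ud h\lesssim t^{s/2}\|f\|_{B^s_p}
\end{equation}
for $0<t\leq1$. The Gaussian bound also shows that, if $|F|\leq\ind_{[0,2\la]}$ and $\la\geq1$, then the kernel of $F(\sqrt L)$ has $L^2$ norm $O(\la^{n/2})$ in each variable. Hence one always has $\Mp(\la)\lesssim\la^{n\alpha(p)}$. Since these kernels are symmetric, $\Wp$, $\Sp$ and $\Mp$ do not change when $p$ is replaced by its conjugate exponent $p'$.

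\subsection{Operators on the circle}\label{subsec:circle}

For positive $w,m\in C(\T)$, let $H=H_{w,m}$ be the operator on $L^2(\T,mw\ud x)$ associated with the form $\int\frac wm|u'|^2\ud x$. That is,
\[
Hu=-\frac1{mw}\Big(\frac wm u'\Big)'.
\]
For an interval $I\subseteq\T$, let $H_I$ be the same operator on $I$ with Dirichlet conditions.

Set $Z:=\int_0^1mw$. The $C^1$ diffeomorphism $y(x):=Z^{-1}\int_0^xmw$ of $\T$ transforms $H$ into
\begin{equation}\label{eq:change}
-\partial_y(a\,\partial_y),\qquad a(y(x))=Z^{-2}w(x)^2.
\end{equation}
Conversely, given a positive $a\in C(\T)$, set $\tau:=\int_0^1a^{-1/2}$. Then $x(y):=\tau^{-1}\int_0^ya^{-1/2}$ transforms $-\partial_y(a\,\partial_y)$ into $\tau^{-2}H_{w,1}$, with $w(x(y))=a(y)^{1/2}$. Both substitutions preserve $L^p$ and $C^r$, for $0<r<1$, up to equivalence of norms.

\begin{lemma}\label{lem:Weyl}
Suppose that $\frac12\leq w,m\leq2$. Let $(u_l)_l$ be an orthonormal basis of eigenfunctions of $H$, or of some $H_I$, with eigenvalues $k_l^2$, where $k_l\geq0$. Then
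\[
\sup_x\sum_{k_l\leq\la}|u_l(x)|^2\leq C\la\quad\text{and}\quad\#\{l\mid k_l\leq\la\}\leq C\la
\]
for all $\la\geq1$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
On $\T$, and on any interval of length at least $\frac12$, one has
\begin{equation}\label{eq:GN}
\|g\|_\infty^2\lesssim\|g\|_2^2+\|g\|_2\|g'\|_2.
\end{equation}
Extend Dirichlet eigenfunctions by zero. Then $\|g\|_\infty^2\lesssim\la\|g\|_2^2$ on the span of the $u_l$ with $k_l\leq\la$. This is equivalent to the first bound, and the second follows by integration.
\end{proof}

\subsection{Constant coefficients}\label{subsec:flat}

Let $L_0=-\dv(A_0\nabla)$ on $\R^n$, where $A_0$ is a constant matrix with $\Lambda^{-1}\leq A_0\leq\Lambda$, and fix a Schwartz function $f$. The classical dispersive estimates give
\begin{equation}\label{eq:disp}
\|\cos(t\sqrt{L_0})f\|_{p'}\lesssim t^{-(n-1)\alpha(p)},\qquad\|e^{itL_0}f\|_{p'}\lesssim t^{-n\alpha(p)}
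\end{equation}
for $t\geq1$ and $1\leq p\leq2$. Since $2\cos^2\theta=1+\cos2\theta$, one also has
\begin{equation}\label{eq:half}
\lim_{t\to\infty}\|\cos(t\sqrt{L_0})f\|_2^2=\tfrac12\|f\|_2^2.
\end{equation}
Both statements are uniform in $A_0$. If $\widehat f\in C_c^\infty(\R^n\setminus\{0\})$, then integration by parts shows that the two functions in \eqref{eq:disp} are $O(|x|^{-N})$ for $|x|\geq Ct$, for every $N$.

\section{Operators with almost no loss}\label{sec:upper}

In this section we construct the examples and prove the main theorem.

\subsection{Definition of the coefficients}\label{subsec:def}

We treat two cases at once:
\[
\veps_j:=j^{-3},\qquad\text{or}\qquad\veps_j:=2^{-rj}\ \text{ for a fixed }0<r<\tfrac12.
\]
Let $N_j$ be the power of two with $N_j\leq j^2/\veps_j<2N_j$, and set
\[
d_j:=2^{-j}N_j,\qquad\ell_j:=16N_jd_j,\qquad E_j:=\sum_{i\geq j}\veps_i.
\]
In both cases $\ell_j\to0$ as $j\to\infty$, and
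\begin{equation}\label{eq:param}
E_j^2=o(\veps_j),\qquad\sum_{i\leq j}\veps_i2^i\lesssim\veps_j2^j,\qquad d_j^{-1}+N_j=o(\veps_j2^j).
\end{equation}
Fix a large $j_0$. For $j\geq j_0$ one then has $\ell_j\leq2^{-10}$ and $N_{j+1}/N_j\in\{1,2\}$. Hence $d_{j+1}\leq d_j$ and $\ell_{j+1}/\ell_j\in\{\frac12,2\}$.

\begin{definition}
Let $j\geq j_0$. A \emph{$j$-cell} is a closed dyadic interval in $\T$ of length $d_j$, and a \emph{$j$-block} is one of length $\ell_j$. A \emph{$j$-window} is the union of two adjacent $j$-blocks. Of the $16N_j$ cells in a $j$-block, the first $2N_j$ are \emph{active} if $j$ is even, and the last $2N_j$ are active if $j$ is odd.
\end{definition}

Label the active cells of each $j$-block from left to right by $\nu=N_j,\dots,3N_j-1$. On the cell $[x_\nu,x_\nu+d_j]$ with label $\nu$, set
\begin{equation}\label{eq:gj}
g_j(x):=\sin\big(\kappa(x-x_\nu)\big),\qquad\kappa:=\frac{2\pi\nu}{d_j}\in2\pi[2^j,3\cdot2^j),
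\end{equation}
and let $g_j:=0$ off the active cells. Then $|g_j|\leq1$, and $g_j$ is Lipschitz with constant $O(2^j)$. Moreover,
\begin{equation}\label{eq:neighbors}
g_{j\pm1}=0\quad\text{on every active $j$-cell}.
\end{equation}
Indeed, of two consecutive levels, one has blocks twice as long as the other. Inside each of the shorter blocks, one of the two levels is active only within the first quarter, and the other only within the last quarter.

Next, let $h_j:\T\to[0,1]$ be continuous, and affine on each $j$-block. Its values at the endpoints of the $j$-blocks will be chosen in Lemma \ref{lem:Wegner}. Set
\[
q:=\sum_{j\geq j_0}\veps_jg_j,\qquad w:=e^q,\qquad m:=1+\sum_{j\geq j_0}4^{-j}h_j,\qquad H:=H_{w,m}.
\]
Then $w$ is continuous. If $\veps_j=2^{-rj}$ then $w\in C^r(\T)$, because $|g_j(x)-g_j(y)|\lesssim\min(1,2^j|x-y|)$. Both $w$ and $m$ tend uniformly to $1$ as $j_0\to\infty$. Since $\ell_j\geq2^{-j}$, we may suppose that
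\[
\tfrac12\leq w\leq2,\qquad1\leq m\leq1.01,\qquad|m'|\leq1.
\]
Finally, we divide the large frequencies into the bands $K_j:=\pi2^j[\frac54,\frac52)$.

\subsection{Mirrors}

The following lemma shows that an eigenfunction is extremely small somewhere in each block. It holds for every choice of the $h_j$.

\begin{lemma}\label{lem:mirror}
For all sufficiently large $j$ the following holds. Let $u$ be a real normalized eigenfunction of $H$ with eigenvalue $k^2$, where $k\in K_j$. Then each $j$-block contains an interval $J$ of length $d_j/2$ such that
\[
\int_J\big(|u|^2+|u'|^2\big)\ud x\leq e^{-j^2/7}.
\]
\end{lemma}

\begin{proof}
All $o(\cdot)$ terms refer to $j\to\infty$, and they are uniform in $k$, $u$ and the block.

We first select a cell which is in resonance with $u$. The quantity $2\pi\nu/d_j-2km(x_\nu)$ is negative for $\nu=N_j$ and positive for $\nu=3N_j-1$. It changes by at most $2\pi/d_j+2kd_j$ from one label to the next, and $2km$ varies by at most $2kd_j\lesssim N_j$ on a cell. By \eqref{eq:param}, there is thus an active cell on which
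\begin{equation}\label{eq:tuned}
|\kappa-2km|=o(\gamma),\qquad\text{where }\gamma:=\tfrac14\kappa\veps_j.
\end{equation}
Here $\kappa$ is as in \eqref{eq:gj}, so $\gamma$ is comparable to $\veps_j2^j$. After a translation this cell is $[0,d_j]$, and we work on it from now on.

Set $v:=wu'/(km)$, so that $u'=kmv/w$ and $v'=-kmwu$. Write
\[
q_-:=\sum_{j_0\leq i<j}\veps_ig_i,\qquad q_+:=\sum_{i>j}\veps_ig_i,\qquad Q:=q-q_-=\veps_j\sin(\kappa x)+q_+.
\]
The function $z:=e^{q_-/2}u+ie^{-q_-/2}v$ is Lipschitz, and a computation gives
\[
z'=-ikm\cosh(Q)\,z+\big(\tfrac12q_-'-ikm\sinh Q\big)\bar z.
\]
Since $|Q|\leq E_j$, it follows from \eqref{eq:param} and \eqref{eq:tuned} that $km\cosh Q=\frac\kappa2+o(\gamma)$ and $km\sinh Q=\frac\kappa2Q+o(\gamma)$. Also, $-\frac i2\kappa\veps_je^{i\kappa x}\sin(\kappa x)=\gamma-\gamma e^{2i\kappa x}$. Hence $\zeta:=e^{i\kappa x/2}z$ satisfies
\begin{equation}\label{eq:zeta}
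\zeta'=(\gamma+b)\bar\zeta+o(\gamma)|\zeta|,\qquad b:=\tfrac12e^{i\kappa x}(q_-'-i\kappa q_+)-\gamma e^{2i\kappa x}.
\end{equation}

The term $b$ is not small compared to $\gamma$, but it oscillates. We claim that $\beta(x):=\int_0^xb$ satisfies
\begin{equation}\label{eq:beta}
|b|\lesssim2^jE_j\quad\text{and}\quad|\beta|\lesssim E_j.
\end{equation}
The first bound follows from \eqref{eq:param}. For the second, note that $\gamma e^{2i\kappa x}$ contributes $O(\veps_j)$ to $\beta$, and that the levels $j\pm1$ contribute nothing, by \eqref{eq:neighbors}.

If $l\leq j-2$, then $[0,d_j]$ lies in a single $l$-cell. There $g_l$ is zero or a sine of frequency at most $6\pi2^l\leq\frac34\kappa$. So the primitive of $e^{i\kappa x}g_l'$ is $O(2^{l-j})$, and these levels together contribute $O(\veps_j)$.

If $l\geq j+2$, then $[0,d_j]$ consists of $d_j/d_l\leq2^{l-j}$ cells of level $l$. On each of them $g_l$ is zero or a sine of frequency at least $2\pi2^l\geq\frac43\kappa$, so the integral of $e^{i\kappa x}g_l$ over any subinterval of such a cell is $O(2^{-l})$. Level $l$ therefore contributes $O(\kappa\veps_l2^{-j})=O(\veps_l)$. This proves \eqref{eq:beta}.

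Now set $\xi:=\zeta-\beta\bar\zeta$. Then $|\xi-\zeta|=o(1)|\zeta|$, and $|\beta\zeta'|\lesssim2^jE_j^2|\zeta|=o(\gamma)|\zeta|$. Hence \eqref{eq:zeta} becomes
\[
\xi'=\gamma\bar\xi+o(\gamma)|\xi|.
\]
For large $j$, the function $\Phi:=\Real(\xi^2)$ thus satisfies
\[
\Phi'\geq\gamma|\xi|^2\geq\gamma|\Phi|.
\]
So $e^{-\gamma x}\Phi$ and $e^{\gamma x}\Phi$ are both nondecreasing. It follows that $\Phi(\frac34d_j)$ and $-\Phi(\frac14d_j)$ are at most $e^{-\gamma d_j/4}\max|\xi|^2$. With $J:=[\frac14d_j,\frac34d_j]$, we obtain
\[
\gamma\int_J|\xi|^2\ud x\leq\Phi(\tfrac34d_j)-\Phi(\tfrac14d_j)\leq2e^{-\gamma d_j/4}\max|\xi|^2.
\]
Here $\gamma d_j\geq\frac\pi2\veps_jN_j>\frac\pi4j^2$. Moreover, $|\xi|^2$ is comparable to $u^2+v^2$, which is $O(k)$ by \eqref{eq:GN}. Hence $\int_J(|u|^2+|u'|^2)\lesssim2^{3j}e^{-j^2/6}$, which suffices.
\end{proof}

\subsection{Localization of eigenfunctions}

Mirrors alone do not localize eigenfunctions, since two distant cavities could have the same resonant frequency. We use the $h_j$ to exclude this.

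\begin{lemma}\label{lem:Wegner}
One can choose $(h_j)_{j\geq j_0}$ such that the following holds for all sufficiently large $j$. If $I$ and $I'$ are disjoint $j$-windows, and if $k,k'\leq2^{j+4}$ are eigenvalues of $\sqrt{H_I}$ and $\sqrt{H_{I'}}$ respectively, then $|k-k'|>2^{-10j}$.
\end{lemma}

\begin{proof}
Choose the values of the $h_j$ at the endpoints of the $j$-blocks independently and uniformly in $[0,1]$, for all $j$. Let $k_l(I)$ be the $l$-th eigenvalue of $\sqrt{H_I}$. It depends continuously on $m$, and $k_l(I)\geq1$ by Poincar\'e's inequality.

Fix $j$, $I$, $I'$ and two indices $l,l'$. Condition on all variables except for the values of $h_j$ at the three block endpoints in $I$. These three values do not influence $m$ on $I'$, so $k_{l'}(I')$ is fixed. If all three are increased by $s>0$, then $m$ increases by $4^{-j}s$ on $I$, and thus by a factor of at least $1+4^{-j}s/2$. By the min-max principle, $k_l(I)$ is divided by at least the same factor, so it decreases by at least $4^{-j}s/2$. Integrating along lines parallel to $(1,1,1)$, we find that
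\[
\mathbb P\big(|k_l(I)-k_{l'}(I')|\leq2^{-10j}\big)\lesssim2^{-8j}.
\]
There are at most $2^j$ windows, and by Lemma \ref{lem:Weyl} only indices $l,l'\lesssim2^j$ matter. The conclusion therefore fails at level $j$ with probability $O(2^{-4j})$, and the Borel--Cantelli lemma applies.
\end{proof}

From now on we fix such a choice.

\begin{proposition}\label{prop:local}
There exists a $j_1\geq j_0$ such that the following holds for $j>j_1$. For each real normalized eigenfunction $u$ of $H$ with eigenvalue $k^2$, where $k\in K_j$, there is an interval of length $6\ell_j$ outside of which $|u|\leq e^{-j^2/70}$.
\end{proposition}

\begin{proof}
Index the $j$-blocks cyclically by $b$, and let $J_b$ be the interval from Lemma \ref{lem:mirror} in block $b$. Let $\chi_b$ rise linearly from $0$ to $1$ on $J_b$, equal $1$ between $J_b$ and $J_{b+1}$, fall linearly to $0$ on $J_{b+1}$, and vanish elsewhere. Then $\sum_b\chi_b=1$, $|\chi_b'|\leq2^{j+1}$, and $\chi_b$ is supported in a $j$-window $I_b$.

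For $\psi\in H_0^1(I_b)$, testing the equation for $u$ against $\chi_b\psi$ gives
\[
\int\frac wm(\chi_bu)'\psi'\ud x-k^2\int mw\,\chi_bu\,\psi\ud x=\int\frac wm\chi_b'\,(u\psi'-u'\psi)\ud x.
\]
By Lemma \ref{lem:mirror} and Poincar\'e's inequality, the right-hand side is $O(2^je^{-j^2/14}\|\psi'\|_2)$. Let $c_l$ be the coefficients of $\chi_bu$ in the eigenbasis of $H_{I_b}$, and write $k_l=k_l(I_b)$. Then
\[
\sum_l|c_l|^2|k_l-k|^2\leq\sum_l|c_l|^2\frac{|k_l^2-k^2|^2}{k_l^2}\lesssim4^je^{-j^2/7}.
\]
For large $j$ it follows that $\|\chi_bu\|_2\min_l|k_l-k|\leq e^{-j^2/15}$.

Call $b$ heavy if $\|\chi_bu\|_2>e^{-j^2/30}$. Since there are at most $2^j$ blocks, some $b$ is heavy. For each heavy $b$, the operator $\sqrt{H_{I_b}}$ has an eigenvalue within $e^{-j^2/30}<2^{-10j-1}$ of $k$. By Lemma \ref{lem:Wegner}, the windows of any two heavy indices intersect, so they all lie in one interval of length $6\ell_j$. On the complement of that interval, $u$ has $L^2$ norm at most $2^je^{-j^2/30}$. Since $\|u'\|_2\lesssim2^j$, an application of \eqref{eq:GN} on the complement concludes the proof.
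\end{proof}

\subsection{Spectral multipliers}

Let $(u_l)_{l\in\N}$ be a real orthonormal eigenbasis of $H$, with eigenvalues $k_l^2$. For $l=(l_1,\dots,l_n)\in\N^n$ set $u_l(x):=\prod_iu_{l_i}(x_i)$. Given scalars $c=(c_l)_{l\in\N^n}$, define $T_c$ by $T_cu_l:=c_lu_l$.

\begin{proposition}\label{prop:mult}
There exists a $C\geq0$ such that the following holds for all $J\geq j_0$ and $1\leq p\leq\infty$. If $|c_l|\leq1$ for all $l$, and $c_l=0$ unless $\max_ik_{l_i}\leq2^J$, then
\[
\|T_c\|_{\La(L^p(\T^n))}\leq C\Big(\sum_{j=j_0}^JN_j\Big)^{2n\alpha(p)}.
\]
\end{proposition}

\begin{proof}
For $j>j_1$ let $\Gamma_j:=\{l\in\N\mid k_l\in K_j\}$, and let $\Gamma_{j_1}$ consist of the finitely many remaining indices. For $y\in\T$, set $\rho_{j,y}(x):=\ell_j$ if $\dist(x,y)\leq6\ell_j$, and $\rho_{j,y}(x):=1$ otherwise. Then $\int\rho_{j,y}^{-1}\leq13$. We claim that
\begin{equation}\label{eq:weighted}
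\int_\T\Big|\sum_{l\in\Gamma_j}b_lu_l(y)u_l(x)\Big|^2\rho_{j,y}(x)\ud x\lesssim\sum_{l\in\Gamma_j}|b_l|^2\big(\ell_j|u_l(y)|^2+4^{-j}\big)
\end{equation}
for all $j\geq j_1$ and all scalars $b_l$. This is trivial for $j=j_1$. For $j>j_1$, orthogonality deals with the region where $\dist(x,y)\leq6\ell_j$. Elsewhere, Proposition \ref{prop:local} and Lemma \ref{lem:Weyl} give $|u_l(x)u_l(y)|\lesssim2^{j/2}e^{-j^2/70}$, and one can use the Cauchy--Schwarz inequality and the bound $\#\Gamma_j\lesssim2^j$. This proves \eqref{eq:weighted}. Again by Lemma \ref{lem:Weyl},
\begin{equation}\label{eq:mass}
\sum_{l\in\Gamma_j}\big(\ell_j|u_l(y)|^2+4^{-j}\big)\lesssim2^j\ell_j+1\lesssim N_j^2.
\end{equation}

Now fix levels $j(1),\dots,j(n)\geq j_1$ and a point $y\in\T^n$, and set
\[
K(x,y):=\sum_{l\in\Gamma_{j(1)}\times\dots\times\Gamma_{j(n)}}c_lu_l(y)u_l(x).
\]
Apply the Cauchy--Schwarz inequality, then \eqref{eq:weighted} in one variable at a time, and finally \eqref{eq:mass}:
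\[
\int_{\T^n}|K(x,y)|\ud x\lesssim\Big(\int_{\T^n}|K(x,y)|^2\prod_{i=1}^n\rho_{j(i),y_i}(x_i)\ud x\Big)^{1/2}\lesssim\prod_{i=1}^nN_{j(i)}.
\]
Summing over the levels $j(i)\leq\max(J,j_1)$ proves the statement for $p=1$, and by symmetry of the kernel also for $p=\infty$. The case $p=2$ is clear, and the Riesz--Thorin theorem gives the rest.
\end{proof}

We are now ready for the main result.

\begin{theorem}\label{thm:main}
Let $\delta>0$, and for $a:\T\to(0,\infty)$ consider $L=-\sum_{i=1}^n\partial_i(a(x_i)\partial_i)$. Then the following assertions hold.
\begin{enumerate}
\item\label{it:cont} There exist an $a\in C(\T)$ with $\|a-1\|_\infty<\delta$, and a $C\geq0$, such that
\[
\Mp(\la)\leq C(\log\la)^{12n\alpha(p)}
\]
for all $1\leq p\leq\infty$ and $\la\geq2$.
\item\label{it:Holder} For each $0<r<\frac12$ there exist an $a\in C^r(\T)$ with $\|a-1\|_\infty<\delta$, and a $C\geq0$, such that
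\[
\Mp(\la)\leq C\big(\la^r(\log\la)^2\big)^{2n\alpha(p)}
\]
for all $1\leq p\leq\infty$ and $\la\geq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Define $a$ by \eqref{eq:change}, with $j_0$ large enough that $\|a-1\|_\infty<\delta$. The change of variables in each coordinate turns $F(\sqrt L)$ into $T_c$, with $c_l=F((\sum_ik_{l_i}^2)^{1/2})$. Now apply Proposition \ref{prop:mult}. One has $\sum_{j\leq J}N_j\lesssim J^6$ if $\veps_j=j^{-3}$, and $\sum_{j\leq J}N_j\lesssim J^22^{rJ}$ if $\veps_j=2^{-rj}$.
\end{proof}

\begin{remark}
Other substitutions give the same theorem for other types of equations. If $\mathrm dy$ is proportional to $(m/w)\ud x$, then one obtains an operator $-\sum_ia(x_i)\partial_i^2$ in non-divergence form. If $\mathrm dy$ is proportional to $m\ud x$, then one obtains a multiple of $-\varrho\dv(\varrho^{-1}\nabla)$ with $\varrho$ scalar. The latter is the acoustic operator of an isotropic medium with constant speed of sound and rough density.
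\end{remark}

\subsection{Sobolev regularity}

We now express Theorem \ref{thm:main} in terms of classical function spaces. For $f\in L^1(\T^n)$, we interpret $F(\sqrt L)f$ as the eigenfunction expansion summed over dyadic frequency bands.

\begin{corollary}\label{cor:Sobolev}
Let $L$ be as in Theorem \ref{thm:main} and let $1\leq p\leq\infty$. Set $\sigma:=0$ in case \eqref{it:cont}, and $\sigma:=2rn\alpha(p)$ in case \eqref{it:Holder}. Let $s<1$ and $0<s'<s-\sigma$. Then there exists a $C\geq0$ such that
\[
\|F(\sqrt L)f\|_{B^{s'}_p(\T^n)}\leq C\sup|F|\,\|f\|_{B^s_p(\T^n)}
\]
for all bounded $F:[0,\infty)\to\mathbb C$ and all $f\in B^s_p(\T^n)$. In particular, this applies to $\cos(t\sqrt L)$, $e^{it\sqrt L}$ and $e^{itL}$, uniformly in $t\in\R$.
\end{corollary}

\begin{proof}
Suppose that $|F|\leq1$ and $\|f\|_{B^s_p}\leq1$, and fix $\sigma<\sigma'<s-s'$. Let $F_0:=F\ind_{[0,1]}$ and $F_J:=F\ind_{(2^{J-1},2^J]}$ for $J\geq1$. Set $f_J:=F_J(\sqrt L)f$ and $L_i:=-\partial_i(a(x_i)\partial_i)$. For $J\geq1$ one has
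\[
f_J=G_J(\sqrt L)\big(f-e^{-4^{-J}L}f\big),\qquad G_J(k):=\frac{F_J(k)}{1-e^{-4^{-J}k^2}}.
\]
The $G_J$ are uniformly bounded, so Proposition \ref{prop:mult} applies to both $G_J(\sqrt L)$ and $4^{-J}L_iG_J(\sqrt L)$. Together with \eqref{eq:heat}, this gives
\[
\|f_J\|_p+4^{-J}\|L_if_J\|_p\lesssim2^{J(\sigma'-s)}.
\]
For $J=0$ this bound follows directly from Proposition \ref{prop:mult}.

The function $P:=a(x_i)\partial_if_J$ satisfies $\partial_iP=-L_if_J$. Integrating $\partial_if_J=P/a$ over a segment of length $h$, we see that
\[
|P(x)|\lesssim h^{-1}|f_J(x+he_i)-f_J(x)|+\int_0^h|L_if_J(x+te_i)|\ud t.
\]
The choice $h=2^{-J}$ yields $\|\nabla f_J\|_p\lesssim2^{J(1+\sigma'-s)}$. By interpolation, $\|f_J\|_{B^{s'}_p}\lesssim2^{J(s'+\sigma'-s)}$, and this is summable.
\end{proof}

\begin{remark}\label{rem:Rn}
In case \eqref{it:cont}, extend $a$ periodically and consider $L$ on $\R^n$. Then $\cos(t\sqrt L):B^s_p(\R^n)\to B^{s'}_p(\R^n)$ for all $0<s'<s<1$, locally uniformly in $t$. To see this, split the data using a smooth partition of unity adapted to cubes of side length $\frac1{10}$. The $B^s_p$ norm is equivalent to the $\ell^p$ sum of the norms of the pieces. For small $t$, finite propagation speed \cite{Sikora} implies that each piece evolves as it does on $\T^n$. For larger $t$, write $\cos(N\theta)$ as a polynomial in $\cos\theta$, and lose $(s-s')/N$ derivatives $N$ times.
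\end{remark}

\begin{remark}
The Hardy spaces for Fourier integral operators are invariant under smooth wave propagators, and they lie between two Sobolev spaces whose orders differ by $(n-1)\alpha(p)$; see \cite{HPR,LRS1}. For the operator in case \eqref{it:cont}, the norm $\sup_{|F|\leq1}\|F(\sqrt L)f\|_p$ defines a space $X^p$ which is invariant under every bounded function of $L$, and $B^\veps_p\subseteq X^p\subseteq L^p$ for all $\veps>0$.
\end{remark}

\section{Lower bounds}\label{sec:lower}

In this section we show that Theorem \ref{thm:main} leaves little room for improvement.

\subsection{General coefficients}

We will magnify the torus. Given an elliptic operator $L$ and $\mu\geq1$, let $L_\mu:=-\dv(A(\cdot/\mu)\nabla)$ on $\R^n/\mu\Z^n$. For $L_0$ as in Section \ref{subsec:flat}, an open cube $Q$ in this torus, and $\psi\in C_c^\infty(Q)$, set
\begin{equation}\label{eq:defE}
\Er\psi:=\psi-(1+L_\mu)^{-1}(1+L_0)\psi.
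\end{equation}
Also fix a real $f\in C_c^\infty(\R^n)$, supported in the unit ball, with $\|f\|_2=1$, and set $v(t):=\cos(t\sqrt{L_0})f$. Then $v(t)$ and $L_0v(t)$ are supported in the ball of radius $1+\sqrt\Lambda\,t$. They are bounded in $H^1$ and in $C^3$, uniformly in $t$ and $A_0$.

\begin{lemma}\label{lem:criterion}
There exist $c>0$ and $T_0\geq2$, depending only on $n$, $\Lambda$ and $f$, such that the following holds. Let $T\geq T_0$ and $4\sqrt\Lambda\,T\leq\mu\leq c\la$. Let $Q$ be a cube of side length $4\sqrt\Lambda\,T$, and place the origin at its center. If
\[
\|\Er v(t)\|_2+\|\Er L_0v(t)\|_2\leq cT^{-2}
\]
for all $0\leq t\leq T$, then $\Wp(\la)\geq cT^{(n-1)\alpha(p)}$ for all $1\leq p\leq\infty$.
\end{lemma}

\begin{proof}
The function $u:=v-\Er v$ takes values in the domain of $L_\mu$. It satisfies $L_\mu u=L_0v+\Er v$, $\partial_t^2u=-L_0v+\Er L_0v$ and $\partial_tu(0)=0$. Hence
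\[
\partial_t^2u+L_\mu u=\Er v+\Er L_0v,
\]
and Duhamel's formula yields $\|v(T)-\cos(T\sqrt{L_\mu})f\|_2\leq3c$. Moreover,
\[
\|f-\ph(\mu\sqrt{L_\mu}/\la)f\|_2\leq\frac\mu\la\|\sqrt{L_\mu}f\|_2\lesssim c.
\]
Set $U:=\cos(T\sqrt{L_\mu})\ph(\mu\sqrt{L_\mu}/\la)$. Since $T/\mu\leq1$, scaling shows that $\|U\|_{\La(L^p)}\leq\Wp(\la)$. By \eqref{eq:half}, $\|v(T)\|_2\geq\frac12$ if $T_0$ is large. For small $c$ and $p\leq2$, it now follows from \eqref{eq:disp} that
\[
\tfrac18\leq|\lb Uf,v(T)\rb|\leq\Wp(\la)\|f\|_p\|v(T)\|_{p'}\lesssim\Wp(\la)T^{-(n-1)\alpha(p)}.
\]
Duality takes care of $p>2$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $L=-\dv(A\nabla)$ be an elliptic operator. Then the following assertions hold for all $1\leq p\leq\infty$ and all sufficiently large $\la$.
\begin{enumerate}
\item\label{it:lower1} One has $\Wp(\la)\gtrsim(\log\la)^{\frac{n-1}{n+5}\alpha(p)}$.
\item\label{it:lower2} If $A\in C^r$ for some $0<r<1$, then $\Wp(\la)\gtrsim\la^{\frac r{2+r}(n-1)\alpha(p)}$.
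\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{it:lower1}: Set $J:=\lfloor\frac12\log_2\la\rfloor$, $h:=\lceil\log_2J\rceil$, $T:=J^{1/(n+5)}$ and $R:=4\sqrt\Lambda\,T$. Proposition \ref{prop:hom} provides a $\mu$ with $R\leq\mu\leq\la^{1/2}R$, a cube of side length $R$ and a matrix $A_0$ such that
\[
T^2\big(\|\Er v(t)\|_2+\|\Er L_0v(t)\|_2\big)\lesssim(h/J)^{1/2}\,T^{(n+4)/2}=h^{1/2}J^{-\frac1{2(n+5)}}
\]
for $0\leq t\leq T$. The right-hand side tends to zero as $\la\to\infty$, so Lemma \ref{lem:criterion} applies.

\eqref{it:lower2}: Take $\mu:=c\la$ and $A_0:=A(0)$, and center $Q$ at the origin. Then $|A(\cdot/\mu)-A_0|\lesssim(T/\la)^r$ on $Q$. Since $\Er\psi=(1+L_\mu)^{-1}(L_\mu-L_0)\psi$, one has $\|\Er\psi\|_2\lesssim(T/\la)^r\|\nabla\psi\|_2$. So Lemma \ref{lem:criterion} applies with $T$ a small multiple of $\la^{r/(2+r)}$.
\end{proof}

\subsection{Separated coefficients}

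Up to logarithms, our H\"older examples confine waves of frequency $\la$ to intervals of length $\la^{2r-1}$. We first show that over shorter distances most waves propagate freely, for any $C^r$ coefficient.

Let $w\in C^r(\T)$ be positive, where $0<r\leq\frac12$, and consider the self-adjoint operator $G:=w^{1/2}H_{w,1}w^{-1/2}$ on $L^2(\T,\mathrm dx)$. Its wave equation has propagation speed at most one \cite{Sikora}. For $\xi\in2\pi\Z$, let $\nu_\xi$ be the spectral measure of $\sqrt G$ associated with $e^{i\xi x}$. This is a probability measure, and $\nu_{-\xi}=\nu_\xi$ because $G$ is real.

\begin{lemma}\label{lem:ballistic}
Let $\la\to\infty$ along a sequence, and let $\ell=\ell(\la)>0$ be such that $\la\ell\to\infty$ and $\ell\la^{1-2r}\to0$. Then, for each $\eta>0$,
\[
\frac1\la\sum_{\xi\in2\pi\Z,\ |\xi|\leq\la}\nu_\xi\big(\{k\geq0\mid\ell\,|k-|\xi||>\eta\}\big)\to0.
\]
\end{lemma}

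\begin{proof}
Note that $\ell\to0$. We first construct exponentially growing solutions. Fix $\sigma>0$, and set $\rho:=\sigma\la$ and $q:=\log w$. Let $q_\rho$ be a mollification of $q$ at scale $1/\rho$, so that $|q-q_\rho|\lesssim\rho^{-r}$ and $|q_\rho'|\lesssim\rho^{1-r}$. For $y\in\T$, solve
\[
\vartheta'=-q_\rho'-2\rho\sinh\beta,\qquad\beta:=\vartheta+q_\rho-q,\qquad\vartheta(y-2\ell)=0,
\]
on $[y-2\ell,y+2\ell]$. For a large $C$, the derivative $\vartheta'$ has the opposite sign to $\vartheta$ whenever $|\vartheta|\geq C\rho^{-r}$. So the solution exists on the whole interval, and $|\beta|\lesssim\rho^{-r}$.

Let $U>0$ solve $U'=\rho e^\beta U$. Then $wU'=\rho e^{\vartheta+q_\rho}U$, and differentiating gives $(wU')'=\rho^2wU$. Moreover, $\rho e^\beta=\rho\cosh\beta-\frac12(\vartheta+q_\rho)'$. After multiplying $U$ by a constant, we therefore have
\begin{equation}\label{eq:growing}
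w(x)^{1/2}U(x)=\exp\big(\rho(x-y)+O(\rho^{-r}+\ell\rho^{1-2r})\big)=(1+o(1))e^{\rho(x-y)},
\end{equation}
uniformly in $y$ and in $|x-y|\leq2\ell$.

Next, fix an even $f\geq0$ in $C_c^\infty(-1,1)$ with $\|f\|_2=1$, and set $f_y(x):=\la^{1/2}f(\la(x-y))$. We claim that
\begin{equation}\label{eq:front}
\lb\cos(d\sqrt G)f_y,f_{y+d}\rb\to\tfrac12
\end{equation}
for all sequences $y=y(\la)$ and $d=d(\la)\leq\ell$ with $\la d\to\infty$. For $0\leq t\leq\ell$, the function $\cos(t\sqrt G)f_y$ is supported within distance $t+1/\la<\frac32\ell$ of $y$. Let $\chi$ be a cutoff which equals $1$ within distance $\frac32\ell$ of $y$, is supported in $(y-2\ell,y+2\ell)$, and is such that $w\chi'$ is smooth. Then $w^{1/2}\chi U$ lies in the domain of $G$, and $Y(t):=\lb\cos(t\sqrt G)f_y,w^{1/2}\chi U\rb$ satisfies $Y''=\rho^2Y$ and $Y'(0)=0$. Hence $Y(d)=\cosh(\rho d)Y(0)$.

Regard $\cos(d\sqrt G)f_y$ as a compactly supported function on $\R$, and set
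\[
g(z):=\la^{-1/2}\big(\cos(d\sqrt G)f_y\big)(y+d+z/\la).
\]
Then $g$ is supported in $(-\infty,1]$ and $\|g\|_2\leq1$. By \eqref{eq:growing}, the identity for $Y(d)$ gives
\[
\int g(z)e^{\sigma z}\ud z\to\frac12\int f(z)e^{\sigma z}\ud z.
\]
The functions $e^{\sigma z}$, for $\sigma>0$, span a dense subspace of $L^2(-\infty,1)$. So $g\to f/2$ weakly, which proves \eqref{eq:front}.

Since the sequences were arbitrary, the average of the left-hand side of \eqref{eq:front} over $y\in\T$ and $d\in[0,\ell]$ also tends to $\frac12$. Write $\widehat f(\xi)=\int e^{-i\xi x}f(x)\ud x$, and consider the probability measure $\nu:=\la^{-1}\sum_\xi|\widehat f(\xi/\la)|^2\,\delta_\xi\otimes\nu_\xi$. Expanding in Fourier series, one finds that the average over $y$ equals $\int\cos(d\xi)\cos(dk)\ud\nu(\xi,k)$. Averaging over $d$ then gives
\[
\int\big(\sinc(\ell(k-|\xi|))+\sinc(\ell(k+|\xi|))\big)\ud\nu(\xi,k)\to1.
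\]
The integral of the second term tends to zero, because $\la\ell\to\infty$. Hence $\ell(k-|\xi|)\to0$ in $\nu$-probability. This suffices, since $\widehat f$ is bounded below on $[-1,1]$.
\end{proof}

\begin{theorem}\label{thm:separated}
Let $0<r\leq\frac12$ and $1\leq p\leq\infty$, and let $L$ be as in \eqref{eq:sep}, with positive $a_1,\dots,a_n\in C^r(\T)$. Then there exists a $c>0$ such that
\[
\Wp(\la)\geq c\la^{2r(n-1)\alpha(p)}\quad\text{and}\quad\Sp(\la)\geq c\la^{2rn\alpha(p)}
\]
for all sufficiently large $\la$.
\end{theorem}

\begin{proof}
We may suppose that $p<2$. By Section \ref{subsec:circle}, a change of variables and a multiplication operator, both invertible on $L^p$, transform $L$ into $\sum_i\tau_i^{-2}G_i$. Here $G_i$ is an operator as above acting in $x_i$, with spectral measures $\nu^i_\xi$. Set $L_0:=-\sum_i\tau_i^{-2}\partial_i^2$ and $|k|_\tau:=(\sum_i\tau_i^{-2}k_i^2)^{1/2}$.

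Suppose that the first inequality fails for every $c$. Then there are a sequence $\la\to\infty$ and numbers $\ell$ as in Lemma \ref{lem:ballistic} such that
\begin{equation}\label{eq:contra}
\Wp(\la)=o\big((\la\ell)^{(n-1)\alpha(p)}\big).
\end{equation}
Set $F(k):=\cos(\ell|k|_\tau)\ph(|k|_\tau/\la)$ for $k\in\R^n$. Conjugate $F(\sqrt{G_1},\dots,\sqrt{G_n})$ by the translations of $\T^n$ and average. The result is a Fourier multiplier $M(D)$ with $\|M(D)\|_{\La(L^p)}\lesssim\Wp(\la)$, and its symbol is
\[
M(\xi)=\int F(k)\ud\nu^1_{\xi_1}(k_1)\cdots\mathrm d\nu^n_{\xi_n}(k_n).
\]
The function $F$ is bounded by $1$, even in each variable, and Lipschitz with constant $O(\ell)$. So Lemma \ref{lem:ballistic} implies that
\begin{equation}\label{eq:symbols}
\la^{-n}\sum_{\xi\in(2\pi\Z)^n,\ |\xi|\leq\la}|M(\xi)-F(\xi)|^2\to0.
\end{equation}

Fix a Schwartz function $\psi\neq0$ whose Fourier transform has compact support in $\{\xi\neq0\mid|\xi|<1,\ |\xi|_\tau<1\}$. Let $f$ be the periodization of $\la^{n/2}\psi(\la\,\cdot)$. Then $g:=F(D)f$ is the periodization of $\la^{n/2}(\cos(\la\ell\sqrt{L_0})\psi)(\la\,\cdot)$. Since $\ell\to0$, periodization changes these two functions on $[-\frac12,\frac12]^n$ by $O(\la^{-N})$, for every $N$. By Section \ref{subsec:flat},
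\[
\|g\|_2\eqsim1,\qquad\|f\|_p\lesssim\la^{-n\alpha(p)},\qquad\|g\|_{p'}\lesssim\la^{n\alpha(p)}(\la\ell)^{-(n-1)\alpha(p)}.
\]
Moreover, $\|M(D)f-g\|_2\to0$ by \eqref{eq:symbols}. Therefore
\[
1\lesssim|\lb M(D)f,g\rb|\lesssim\Wp(\la)(\la\ell)^{-(n-1)\alpha(p)},
\]
which contradicts \eqref{eq:contra}.

For the second inequality, use $F(k):=\exp(i\ell|k|_\tau^2/\la)\ph(|k|_\tau/\la)$, which is again Lipschitz with constant $O(\ell)$. Then $g$ is the periodization of $\la^{n/2}(e^{i\la\ell L_0}\psi)(\la\,\cdot)$, and the same argument applies with the second estimate in \eqref{eq:disp}.
\end{proof}

\begin{remark}
Let $0<r\leq\frac12$, and call the infimum of all $\sigma$ with $\Sp(\la)\lesssim\la^\sigma$ the loss of the Schr\"odinger group. Theorems \ref{thm:main} and \ref{thm:separated}, with the general bound in Section \ref{subsec:elliptic} for $r=\frac12$, show that its minimum over separated operators with $C^r$ coefficients is exactly $2rn\alpha(p)$. The same is true for $\Mp$.
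\end{remark}

\appendix

\section{Homogenization at some scale}\label{sec:hom}

Here we prove that every elliptic operator is close to one with constant coefficients on some cube, with quantitative control of its size. No periodicity or stationarity is assumed. The energies and the two-scale expansion that we use are standard; see \cite{DM,AKM}.

\begin{proposition}\label{prop:hom}
Let $L$ be an elliptic operator, let $h,J\in\N$ with $h\leq J$, and let $R\geq1$. Then there exist a $\mu\in[R,2^JR]$, a cube $Q\subseteq\R^n/\mu\Z^n$ of side length $R$, and a constant symmetric matrix $\Lambda^{-1}\leq A_0\leq\Lambda$, such that the operator in \eqref{eq:defE} satisfies
\[
\|\Er\psi\|_2\leq C\big((h/J)^{1/2}+2^{-h}R\big)R^{n/2}\|\psi\|_{C^3}
\]
for all $\psi\in C_c^\infty(Q)$. Here $C$ depends only on $n$ and $\Lambda$.
\end{proposition}

\begin{proof}
For a cube $P$, define a symmetric matrix $A_P$ by
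\[
e\cdot A_Pe:=\min_{\chi\in H_0^1(P)}\fint_P(e+\nabla\chi)\cdot A(e+\nabla\chi),\qquad e\in\R^n,
\]
and let $\chi_{P,e}$ be the minimizer. Then $\Lambda^{-1}\leq A_P\leq\Lambda$. By the Euler--Lagrange equation, $A(e+\nabla\chi_{P,e})$ is divergence free in $P$ and has average $A_Pe$.

Suppose that a cube $Q$ is divided into equal subcubes $P$, and set $\chi_e:=\sum_P\chi_{P,e}\in H_0^1(Q)$. Let $\overline A_Q$ be the average of the $A_P$. The Euler--Lagrange equation in $Q$ gives
\begin{equation}\label{eq:defect}
\fint_Q\nabla(\chi_e-\chi_{Q,e})\cdot A\nabla(\chi_e-\chi_{Q,e})=e\cdot(\overline A_Q-A_Q)e.
\end{equation}
In particular, $\overline A_Q\geq A_Q$.

Let $\Theta_j$ be the average of $\tr(A_Q^2)$ over the dyadic cubes $Q\subseteq\T^n$ of side length $2^{-j}$. Divide each of these into subcubes $P$ of side length $2^{-j-h}$. Then $\Theta_{j+h}-\Theta_j$ is the average over $Q$ of
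\[
D_Q:=2^{-nh}\sum_{P\subseteq Q}\tr\big((A_P-A_Q)^2\big)+2\tr\big(A_Q(\overline A_Q-A_Q)\big).
\]
Both terms are nonnegative, and the second is at least $2\Lambda^{-1}\tr(\overline A_Q-A_Q)$. Since $0\leq\Theta_j\leq n\Lambda^2$, there are a $j\in\{h,2h,\dots,\lfloor J/h\rfloor h\}$ and a dyadic cube $Q$ of side length $2^{-j}$ with $D_Q\lesssim h/J$. Set $A_0:=A_Q$ and $\mu:=2^jR$.

Now magnify by $\mu$, keeping the same notation. Then $Q$ has side length $R$, and each $P$ has side length $2^{-h}R$. Write
\[
\eta:=\big((h/J)^{1/2}+2^{-h}R\big)R^{n/2},\qquad\chi_i:=\chi_{e_i},\qquad V_i:=A(e_i+\nabla\chi_i)-A_0e_i.
\]
The $L^2(Q)$ norms of $\nabla\chi_i$ and $V_i$ are $O(R^{n/2})$. We need three further estimates:
\begin{align*}
\|\chi_i\|_{L^2(Q)}&\lesssim\eta,\\
\Big|\int_QV_i\cdot\nabla\theta\Big|&\lesssim\eta\|\nabla\theta\|_2&&\text{for }\theta\in H_0^1(Q),\\
\Big|\int_QV_i\cdot X\Big|&\lesssim\eta\|X\|_{H^1(Q)}&&\text{for vector fields }X\in H^1(Q).
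\end{align*}
The first is Poincar\'e's inequality on each $P$. In the second, one may replace $V_i$ by $A\nabla(\chi_i-\chi_{Q,e_i})$ and then use \eqref{eq:defect}. For the third, note that $V_i$ has average $(A_P-A_0)e_i$ on $P$. The bound for $D_Q$ controls these averages, and Poincar\'e's inequality for $X$ on each $P$ controls the remainder.

Let $\psi\in C_c^\infty(Q)$, and set $\widetilde\psi:=\psi+\sum_i\chi_i\partial_i\psi$. For $\theta\in H^1(\R^n/\mu\Z^n)$, the pairing of $(1+L_\mu)\widetilde\psi-(1+L_0)\psi$ with $\theta$ equals
\[
\sum_{i=1}^n\int_Q\Big(\chi_i\,\theta\,\partial_i\psi+\chi_i\,A\nabla\partial_i\psi\cdot\nabla\theta+V_i\cdot\nabla(\theta\,\partial_i\psi)-V_i\cdot\theta\nabla\partial_i\psi\Big).
\]
By the three estimates, this is $O(\eta\|\psi\|_{C^3}\|\theta\|_{H^1})$. The operator $(1+L_\mu)^{-1}:H^{-1}\to H^1$ is bounded uniformly in $\mu$, so
\[
\|\widetilde\psi-(1+L_\mu)^{-1}(1+L_0)\psi\|_2\lesssim\eta\|\psi\|_{C^3}.
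\]
Since also $\|\widetilde\psi-\psi\|_2\lesssim\eta\|\psi\|_{C^1}$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Springer, 2019.

\bibitem{Aronson} D.~G.~Aronson, Bounds for the fundamental solution of a parabolic equation, \emph{Bull. Amer. Math. Soc.} 73 (1967), 890--896.

\bibitem{CZ} C.~Castro and E.~Zuazua, Concentration and lack of observability of waves in highly heterogeneous media, \emph{Arch. Ration. Mech. Anal.} 164 (2002), 39--72.

\bibitem{CDS} F.~Colombini, E.~De Giorgi and S.~Spagnolo, Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 6 (1979), 511--559.

\bibitem{DM} G.~Dal Maso and L.~Modica, Nonlinear stochastic homogenization and ergodic theory, \emph{J. Reine Angew. Math.} 368 (1986), 28--42.

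\bibitem{DK} H.~von Dreifus and A.~Klein, A new proof of localization in the Anderson tight binding model, \emph{Comm. Math. Phys.} 124 (1989), 285--299.

\bibitem{FP} D.~Frey and P.~Portal, $L^p$ estimates for wave equations with specific $C^{0,1}$ coefficients, arXiv:2010.08326.

\bibitem{GMP} I.~Ya.~Goldsheid, S.~A.~Molchanov and L.~A.~Pastur, A pure point spectrum of the stochastic one-dimensional Schr\"odinger operator, \emph{Funct. Anal. Appl.} 11 (1977), 1--8.

\bibitem{HPR} A.~Hassell, P.~Portal and J.~Rozendaal, Off-singularity bounds and Hardy spaces for Fourier integral operators, \emph{Trans. Amer. Math. Soc.} 373 (2020), 5773--5832.

\bibitem{HR} A.~Hassell and J.~Rozendaal, $L^p$ and $\mathcal H^p_{FIO}$ regularity for wave equations with rough coefficients, \emph{Pure Appl. Anal.} 5 (2023), 541--599.

\bibitem{KST} C.~E.~Kenig, R.~J.~Stanton and P.~A.~Tomas, Divergence of eigenfunction expansions, \emph{J. Funct. Anal.} 46 (1982), 28--44.

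\bibitem{KoST} H.~Koch, H.~F.~Smith and D.~Tataru, Sharp $L^q$ bounds on spectral clusters for H\"older metrics, \emph{Math. Res. Lett.} 14 (2007), 77--85.

\bibitem{LR} D.~Lee and A.~Rose, Local smoothing for wave equations with rough coefficients, arXiv:2612.42675.

\bibitem{Littman} W.~Littman, The wave operator and $L_p$ norms, \emph{J. Math. Mech.} 12 (1963), 55--68.

\bibitem{LRS1} N.~Liu, J.~Rozendaal and L.~Song, The Hardy spaces $\mathcal H^p_{FIO}(\R^n)$ for Fourier integral operators for $p<1$, arXiv preprint, 2025.

\bibitem{LRS2} N.~Liu, J.~Rozendaal and L.~Song, $\mathcal H^1$ and $\mathrm{bmo}$ regularity for wave equations with rough coefficients, arXiv:2502.02511.

\bibitem{Miyachi} A.~Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 27 (1980), 331--354.

\bibitem{Peral} J.~C.~Peral, $L^p$ estimates for the wave equation, \emph{J. Funct. Anal.} 36 (1980), 114--145.

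\bibitem{SSS} A.~Seeger, C.~D.~Sogge and E.~M.~Stein, Regularity properties of Fourier integral operators, \emph{Ann. of Math. (2)} 134 (1991), 231--251.

\bibitem{Sikora} A.~Sikora, Riesz transform, Gaussian bounds and the method of wave equation, \emph{Math. Z.} 247 (2004), 643--662.

\bibitem{Smith} H.~F.~Smith, A Hardy space for Fourier integral operators, \emph{J. Geom. Anal.} 8 (1998), 629--653.

\bibitem{Strichartz} R.~S.~Strichartz, Laplacians on fractals with spectral gaps have nicer Fourier series, \emph{Math. Res. Lett.} 12 (2005), 269--274.

\bibitem{SFSK} R.~Szip\H{o}cs, K.~Ferencz, C.~Spielmann and F.~Krausz, Chirped multilayer coatings for broadband dispersion control in femtosecond lasers, \emph{Opt. Lett.} 19 (1994), 201--203.

\bibitem{Wegner} F.~Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981), 9--15.

\end{thebibliography}

\end{document}
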